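# Global stabilization of water waves by a localized absorbing beach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full nonlinear water wave equations on a torus of any dimension, in finite or infinite depth, damped by a pressure feedback with an arbitrary smooth profile $\chi\ge0$, $\chi\not\equiv0$. For pure gravity waves with the sponge layer of Clamond, Fructus, Grue and Kristiansen, or with Alazard's feedback, small solutions are global and converge to rest. For a localized sponge layer satisfying the geometric control condition we obtain the sharp decay rate. With surface tension, global stabilization holds for these laws and for the pneumatic law $P=\chi\partial_t\eta$. Without surface tension the pneumatic law is ill-posed: there are arbitrarily small smooth data with no regular solution on any time interval.

## 1. Introduction

### 1.1 The problem

Let $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ with $d\ge1$. The fluid occupies $\{-h<y<\eta(t,x)\}$, where $0<h\le\infty$. Let $\psi$ be the trace of the velocity potential and $G(\eta)$ the Dirichlet–Neumann operator. For $U=(\eta,\psi)$ put
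$$\mathcal G=G(\eta)\psi,\quad B=\frac{\mathcal G+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\quad V=\nabla\psi-B\nabla\eta,\quad \mathcal B=\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)B^2 .$$
With gravity scaled to $1$, surface tension $\kappa\ge0$ and external pressure $P$, the equations are
$$\partial_t\eta=\mathcal G,\qquad \partial_t\psi=-\eta+\kappa\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\mathcal B-P+c(t). \tag{1.1}$$
Both $\eta$ and $\psi$ have mean zero, which determines $c(t)$. The energy is
$$\mathcal H(U)=\int \Big(\tfrac12\psi\, G(\eta)\psi+\tfrac12\eta^2+\kappa\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big)dx .$$

Fix $\chi\in C^\infty(\mathbb T^d)$ with $\chi\ge0$ and $\chi\not\equiv0$. We consider four feedback laws.

* **(P1)** $P=\Delta^{-1}\operatorname{div}(\chi\nabla\psi)$. This is the sponge layer of [CFGK], which motivates [AMW].
* **(P2)** $P=\chi\psi$.
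* **(P3)** $P=\Delta^{-1}\operatorname{div}(\chi\nabla(-\Delta)^{-1}\partial_t\eta)$. For $d=1$ and even $\chi$ and $U$ (a tank with vertical walls), this is the law of [A2].
* **(P4)** $P=\chi\partial_t\eta$. This is the pneumatic law studied in [A1].

The basic question is whether these laws stabilize (1.1): do small solutions exist for all time and return to rest?

### 1.2 Previous results

Alazard proved conditional decay theorems for $d=1$. For $\kappa>0$, (P4) and suitable $\chi$, the energy decays exponentially as long as a regular solution exists and stays small [A1]. The lifespan announced there is $c/\varepsilon$ for data of size $\varepsilon$. The recent extension to constant vorticity [DZ] is also conditional.

For $\kappa=0$ and (P3), Alazard [A2] proved decay assuming existence and a bound on the frequency localization of the solution. He noted that his method does not apply to the law of [CFGK]. He also left open the Cauchy problem for pneumatic damping, which he suspected to be ill-posed.

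For the sponge layer, Moon proved local well-posedness when $\kappa>0$ [M1], and a lifespan $c/\varepsilon$ for a toy model [M2]. Alazard, Marzuola and Wang [AMW] proved the sharp energy decay rate $t^{-2}$ for the linear model $u_{tt}+|D|u+\chi u_t=0$. Further linear results are in [KW, WW].

Global solutions are known when damping acts on the whole fluid [Li]. Local exact controllability is known when $\kappa>0$ [ABH, Z]. To our knowledge, no global existence theorem was available for (1.1) with any of (P1)–(P4) and localized $\chi$.

### 1.3 Results

We write $\|\cdot\|_r$ for the $H^r$ norm of a function or a pair, $\|\cdot\|=\|\cdot\|_0$, and $\Lambda=(-\Delta)^{1/2}$. Let $X^r$ be the space of mean-zero pairs in $H^r\times H^{r+1/2}$ if $\kappa=0$, and in $H^{r+1}\times H^{r+1/2}$ if $\kappa>0$. Near rest, $\mathcal H(U)\simeq\|U\|_{X^0}^2$. **Fix an integer $m>d/2+4$.**

The geometric control condition (GCC) says that every half-line in $\mathbb T^d$ meets $\{\chi>0\}$. It is automatic when $d=1$. Define $\gamma$ by the following table, in which "exp" marks exponential decay.

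| law | $\kappa=0$, any $\chi$ | $\kappa=0$, GCC | $\kappa>0$, any $\chi$ | $\kappa>0$, GCC |
|---|---|---|---|---|
| (P1), (P2) | $1/3$ | $2$ | $1$ | exp |
| (P3) | $1/2$ | $1$ | $1$ | $1$ |
| (P4) | see Theorem 3 | see Theorem 3 | $1/2$ | exp |

For $\kappa=0$ regularity is measured, as usual, with Alinhac's good unknown:
$$\mathcal N_s(U)=\|U\|_s+\|\Lambda^s\psi-B\Lambda^s\eta\|_{1/2}.$$
Near rest, $\|U\|_s\le \mathcal N_s(U)\lesssim\|U\|_{s+1/2}$.

**Theorem 1 (gravity waves).** *Let $\kappa=0$, let $P$ be (P1), (P2) or (P3), and put $s_0=2m+6$. There is $\varepsilon_0>0$ with the following properties.*

*(a) If $\mathcal N_{s_0}(U_0)\le\varepsilon_0$, then (1.1) has a unique solution $U\in C([0,\infty);H^{2m})$ with $U(0)=U_0$. For every even $s\ge s_0$ with $\mathcal N_s(U_0)<\infty$, and all $t\ge0$,*
$$\mathcal N_s(U(t))\le C_s\,\mathcal N_s(U_0),\qquad \mathcal H(U(t))\le C_s(1+t)^{-2\gamma s}\mathcal N_s(U_0)^2 .$$
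*In particular, for smooth data every Sobolev norm decays faster than any power of $t$.*

*(b) Suppose $\chi$ vanishes on a nonempty open set. For every even $s\ge s_0$, $0<\varepsilon\le\varepsilon_0$ and $t\ge1$, there is a smooth $U_0$ with $\mathcal N_{s_0}(U_0),\mathcal N_s(U_0)\le\varepsilon$ and $\mathcal H(U(t))\ge c_s\varepsilon^2t^{-4s}$. Thus the exponent $\gamma=2$ is sharp.*

**Theorem 2 (gravity–capillary waves).** *Let $\kappa>0$, let $P$ be any of (P1)–(P4), and let $s\in3\mathbb N$ with $s>2m+6$. If $\|U_0\|_{X^s}$ is small enough, then (1.1) has a unique solution $U\in C([0,\infty);H^{2m})$ with $U(0)=U_0$, and*
$$\|U(t)\|_{X^s}\le C\|U_0\|_{X^s},\qquad \mathcal H(U(t))\le C(1+t)^{-2\gamma s}\|U_0\|_{X^s}^2 .$$
*In the cases marked "exp", $\mathcal H(U(t))\le Ce^{-ct}\mathcal H(U_0)$.*

**Theorem 3 (ill-posedness of pneumatic damping).** *Let $d=1$, $\kappa=0$ and $P=\chi\partial_t\eta$. There is $\delta_1>0$ such that the following holds for every smooth $\eta_0$ with $\|\eta_0\|_{10}<\delta_1$, for instance $\eta_0=0$.*

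*(a) If $U\in C([0,T];H^{10})$, $T>0$, solves (1.1) with data $(\eta_0,\psi_0)$, then $\psi_0$ is $C^\infty$ near every point where $\chi V|_{t=0}\neq0$.*

*(b) For all $\psi_0$ in a dense $G_\delta$ set of mean-zero $C^\infty$ functions, there is no solution in $C([0,T];H^{11})$ with data $(\eta_0,\psi_0)$, for any $T>0$.*

We do not claim that the exponents other than $\gamma=2$ are optimal.

### 1.4 Method

The linear decay of gravity waves loses derivatives, and the equations are quasilinear. As in the two-tier method of Guo and Tice [GT], we therefore show that a high norm stays bounded while a low norm decays integrably. This requires a high-order energy inequality with no linear error term.

The usual water wave energy has such an error, because derivatives do not commute with $\chi$. The norm defined by a power of the damped linear generator has none (compare [M2]), but it loses derivatives on the nonlinear terms. We show that the two corrections can be added. The linear correction has order $-1/2$, which exactly compensates the order $1/2$ of the quasilinear dispersive term.

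Theorem 3 has a different mechanism. The pressure acts in the laboratory frame, while short gravity waves are carried by the current $V$. At principal order this gives a complex growth rate $\mu|\xi|$ with $\mu^2+\chi\mu=i\chi V$, and one root has positive real part.

## 2. Preliminaries

Fourier multipliers are taken to vanish at frequency $0$. We write $G_0=G(0)=\Lambda\tanh(h\Lambda)$ and $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. The class $\Psi^\mu$ consists of pseudodifferential operators with symbols in $S^\mu_{1,0}$.

For $K\in\Psi^\mu$, $0\le\mu\le1$ and $0\le r\le1-\mu$, we use the standard commutator bound
$$\|[K,f]u\|_r\le C_K\|f\|_{m-2}\|u\|_{r+\mu-1}. \tag{2.1}$$
It follows by expanding $f$ in Fourier series, since for $f=e^{ik\cdot x}$ the operator norm is $O(|k|)$. It is uniform over bounded sets of symbols.

Let $\dot U=(\dot\eta,\dot\psi)$ and $\dot\omega=\dot\psi-B\dot\eta$. Lannes' shape derivative formula [L, Chapter 3] and direct differentiation of $\mathcal B$ give
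$$d\mathcal G[\dot U]=G(\eta)\dot\omega-\operatorname{div}(V\dot\eta),\qquad d\mathcal B[\dot U]+B\,d\mathcal G[\dot U]=V\cdot(\nabla\dot\psi-B\nabla\dot\eta). \tag{2.2}$$

**Lemma 2.1.** *There is $\delta_0\in(0,\frac12)$ such that the following holds for $\|U\|_m\le2\delta_0$.*

*(a) For $\frac12\le r\le m-1$, the map $\eta\mapsto G(\eta)$ is analytic from $H^m$ to $\mathcal L(H^r,H^{r-1})$, with bounded derivatives.*

*(b) For $F\in\{\mathcal G,B,V,\mathcal B\}$, $j\ge1$ and $\frac12\le r\le m-2$,*
$$\|d^jF(U)[U_1,\dots,U_j]\|_{r-1}\le C_j\|U_1\|_r\prod_{i\ge2}\|U_i\|_m. \tag{2.3}$$

*(c) For real $f$ and every real vector field $W$,*
$$|\langle G(\eta)f,W\cdot\nabla f\rangle|\le C\|W\|_{W^{1,\infty}}\|G_0^{1/2}f\|^2 .$$

*Proof.* (a) Let $\mathcal S=\mathbb T^d\times(-h,0)$ and choose $\theta\in C_c^\infty((-h,0])$ with $\theta(0)=1$. The change of variables $y=z+\theta(z)\eta(x)$ turns Laplace's equation into $\operatorname{div}((I+\mathcal M)\nabla\varphi)=0$ on $\mathcal S$. The matrix $\mathcal M\in L^\infty_zH^{m-1}_x$ is analytic in $\eta$ and vanishes at $\eta=0$.

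Let $\mathcal Ef$ be the gradient of the flat harmonic extension of $f$. Let $\Pi$ be the orthogonal projection of $L^2(\mathcal S)$ onto gradients of functions vanishing at $z=0$. The variational formulation gives
$$\nabla\varphi=(I+\Pi\mathcal M)^{-1}\mathcal Ef,\qquad G(\eta)=\mathcal E^*(I+\mathcal M)(I+\Pi\mathcal M)^{-1}\mathcal E. \tag{2.4}$$
The operator $\mathcal E$ maps $H^r$ to $L^2_zH_x^{r-1/2}$, and $\mathcal E^*$ maps this space to $H^{r-1}$. On this space $\Pi$ has norm at most $1$, since it commutes with multipliers in $x$, and $\mathcal M$ has norm $O(\|\eta\|_m)$. A Neumann series proves (a).

(b) By (a), $B$ and $V$ are analytic from $H^m$ to $H^{m-2}$. Elements of $H^{m-2}$ multiply $H^\sigma$ for $|\sigma|\le m-2$. By (2.2), $U\mapsto d\mathcal G(U)$ is therefore analytic with values in $\mathcal L(H^r,H^{r-1})$. This gives (2.3) for $\mathcal G$. The other three maps are pointwise analytic functions of $\mathcal G$, $\nabla\eta$ and $\nabla\psi$.

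(c) Let $\phi$ be the harmonic extension of $f$ to the fluid. The field $\widetilde W=\theta(y-\eta)(W,W\cdot\nabla\eta)$ is tangent to the surface and vanishes near the bottom. Green's formula gives
$$\langle G(\eta)f,W\cdot\nabla f\rangle=\iint\nabla\phi\cdot\nabla(\widetilde W\cdot\nabla\phi)=\iint\Big(\nabla\widetilde W(\nabla\phi,\nabla\phi)-\tfrac12|\nabla\phi|^2\operatorname{div}\widetilde W\Big).$$
Finally $\iint|\nabla\phi|^2\simeq\|G_0^{1/2}f\|^2$. ∎

In Sections 2–5 we write $\delta=\|U\|_{2m}$ and assume $\delta\le\delta_0$. We may decrease $\delta_0$, but never in a way that depends on $s$.

Let $s\ge2m$, $j\ge2$ and $n_1\ge\dots\ge n_j\geq 0$. Suppose $\sum n_i\le s$, $0\le r\le m$ and $n_1+r\le s$. Then
$$\|U\|_{n_1+r}\prod_{i\ge2}\|U\|_{n_i+m}\le C_s\,\delta\,\|U\|_s. \tag{2.5}$$
Indeed, each index on the left is at most $s$, and the excesses of these indices over $2m$ add up to at most $s-2m$. So (2.5) follows by interpolation between $H^{2m}$ and $H^s$.

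The maps $F$ of Lemma 2.1(b) commute with translations. Hence $\partial^\alpha F(U)$ is a linear combination of terms
$$d^jF(U)[\partial^{\alpha_1}U,\dots,\partial^{\alpha_j}U],\qquad \textstyle\sum\alpha_i=\alpha,\quad|\alpha_1|\ge\dots\ge|\alpha_j|\ge1. \tag{2.6}$$
Using (2.3) and (2.5) with $r=1$, we get, for integers $s\ge2m$,
$$\|F(U)-dF(0)U\|_{s-1}\le C_s\,\delta\,\|U\|_s. \tag{2.7}$$
The same expansion shows that $F:H^s\to H^{s-1}$ is Lipschitz on bounded subsets of $H^s\cap\{\delta\le\delta_0\}$.

## 3. Linear decay

In this section we exclude the case of (P4) with $\kappa=0$. Put $\Theta=1-\kappa\Delta$ and $\Omega=(G_0\Theta)^{1/2}$. The order of $\Omega$ is $p=1/2$ if $\kappa=0$ and $p=3/2$ if $\kappa>0$.

Up to a constant, (P3) and (P4) read $P=\mathcal K\mathcal G$, where $\mathcal K=\mathcal K^*\ge0$ has order $-2$ and $0$ respectively. With this substitution, write (1.1) as $\partial_tU=\mathcal F(U)$. The linearization at rest is
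$$AU=(G_0\psi,\,-\Theta\eta-\mathcal D\psi),\qquad \mathcal D=M^{-1}DM,\qquad D=\Gamma^*\chi\Gamma .$$
The multipliers $M$ and $\Gamma$ are listed below. In each case $|\Gamma(\xi)|\simeq|\xi|^b$.

| | (P1) | (P2) | (P3) | (P4) |
|---|---|---|---|---|
| $M$ | $\Lambda$ | $1$ | $G_0^{1/2}$ | $G_0^{1/2}$ |
| $\Gamma$ | $\nabla\Lambda^{-1}$ | $1$ | $\nabla\Lambda^{-2}G_0^{1/2}$ | $G_0^{1/2}$ |
| $b$ | $0$ | $0$ | $-1/2$ | $1/2$ |

In the variable $v=(M\Omega^{-1}\Theta\eta,M\psi)$, the operator $A$ becomes
$$\mathbb A=\Omega J-\operatorname{diag}(0,D).$$
It is dissipative on mean-zero $L^2$ pairs. Since $2b\le p$, solving $\mathbb Av=f$ first for $v_2$ and then for $v_1$ shows that $\mathbb A:H^{r+p}\to H^r$ is an isomorphism of mean-zero spaces for every $r$. So $\mathbb A$ generates a contraction semigroup and has compact resolvent.

We use two published results.

* **Observability** [K, AM]. The Schrödinger group on $\mathbb T^d$ is observable from every nonempty open set. In particular there is $C$ such that every eigenfunction $u$ of $\Delta$ satisfies
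$$\|u\|\le C\|\sqrt\chi\,u\|. \tag{3.1}$$
* **Resolvent criteria.** Let $\mathbb A$ generate a bounded semigroup on a Hilbert space, with no imaginary spectrum and $\|(i\tau-\mathbb A)^{-1}\|=O(|\tau|^k)$ as $|\tau|\to\infty$. If $k>0$, then $\|e^{t\mathbb A}\mathbb A^{-1}\|=O(t^{-1/k})$ [BT]. If $k=0$, the semigroup decays exponentially (Gearhart–Prüss).

**Proposition 3.1.** *We have $\|e^{tA}\|_{X^0\to X^0}\le C$ and $\|e^{tA}\|_{X^p\to X^0}\le C(1+t)^{-p\gamma}$. In the cases marked "exp", $\|e^{tA}\|_{X^0\to X^0}\le Ce^{-ct}$.*

The proof adapts arguments from [AL, CPSST, AMW].

*Proof.* It suffices to prove the corresponding bounds for $e^{t\mathbb A}$ with base space $L^2$. Commuting with powers of $\mathbb A$ and interpolating then transfers them to every $H^r$.

If $\mathbb Av=i\tau v$ with $\tau$ real, then $\chi\Gamma v_2=0$, so $\Omega^2v_2=\tau^2v_2$. Thus $\Gamma v_2$ is a trigonometric polynomial vanishing on an open set, and $v=0$. By conjugation symmetry it remains to bound the resolvent for large $\tau>0$.

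Let $(i\tau-\mathbb A)v=f$ with $v$ smooth, and define $\lambda$ by $\Omega(\lambda)=\tau$. Then
$$e^2:=\|\sqrt\chi\,\Gamma v_2\|^2\le\|f\|\|v\|,\qquad \|v_1\|\lesssim\|v_2\|+\|f\|. \tag{3.2}$$
The second bound follows from $(\Omega+\tau)(v_1+iv_2)=f_2-if_1-Dv_2$.

*Step 1: an escape function.* Assume GCC. By compactness there is $L$ with $\int_0^L\chi(x+r\vartheta)\,dr\ge c>0$ for all $x$ and all unit vectors $\vartheta$. With $\vartheta=\xi/|\xi|$, set
$$q(x,\xi)=\int_0^L(L-r)\chi(x+r\vartheta)\,dr\ge0 .$$
Then $\vartheta\cdot\nabla_xq+L\chi\ge c$. Let $Q\in\Psi^0$ be self-adjoint with principal symbol $q$. Gårding's inequality gives
$$\tfrac c2\|u\|^2\le\langle i[\Lambda,Q]u,u\rangle+L\|\sqrt\chi u\|^2+C\|u\|^2_{-1/2}. \tag{3.3}$$

*Step 2: a general resolvent bound.* Inequality (3.1) holds for all $u$ with spectrum in the window $\big||\xi|-\lambda\big|\le\ell$, where $\ell=c_0/\lambda$ in general, $\ell=c_0$ under GCC, and $c_0$ is small. In the first case the window contains at most one eigenvalue of $\Lambda$. In the second case use (3.3) and $|\langle[\Lambda-\lambda,Q]u,u\rangle|\le C\ell\|u\|^2$.

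Split $v=v^\flat+v^\sharp$ into the parts inside and outside the window. Put $\rho=\ell\lambda^{p-1}$. Outside the window,
$$\frac{|\Gamma(\xi)|^j}{|\Omega(\xi)-\tau|}\lesssim\frac{\lambda^{jb}}{\rho},\qquad j=0,1,2 .$$
This is checked separately for $|\xi|\le\lambda/2$, $|\xi|\simeq\lambda$ and $|\xi|\ge2\lambda$, using $-1\le2b\le p$. Since $(i\tau-\Omega J)v=f-(0,\Gamma^*\chi\Gamma v_2)$, we get
$$\|v_2^\sharp\|+\lambda^{-b}\|\Gamma v_2^\sharp\|\lesssim\rho^{-1}(\|f\|+\lambda^be).$$
Applying (3.1) to $\Gamma v_2^\flat$ gives $\lambda^b\|v_2^\flat\|\lesssim e+\|\Gamma v_2^\sharp\|$. With (3.2) and Young's inequality,
$$\|v\|\lesssim(1+\lambda^{-2b}+\lambda^{2b}\rho^{-2})\|f\| .$$
This factor is bounded in the "exp" cases. It is $O(\lambda^{1/\gamma})=O(\tau^{1/(p\gamma)})$ for every other entry of the table except $\gamma=2$.

*Step 3: the entry $\gamma=2$.* Here $\Omega^2-\Lambda$ is smoothing and $D-\chi\in\Psi^{-1}$. The function $u=v_2+(\Omega+\tau)^{-1}f_1$ satisfies
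$$(\Omega^2-\tau^2+i\tau D)u=F,\qquad\|F\|\lesssim\tau\|f\| .$$
Pair with $u$ and with $Qu$ and take imaginary parts:
$$\tau\langle Du,u\rangle\le\|F\|\|u\|,\qquad \tfrac12\langle i[\Omega^2,Q]u,u\rangle+\tau\operatorname{Re}\langle Du,Qu\rangle\le C\|F\|\|u\| .$$
Since $q\chi\ge0$, the sharp Gårding inequality gives $\operatorname{Re}\langle Du,Qu\rangle\ge-C\|u\|_{-1/2}^2$. By (3.3),
$$\|u\|^2\lesssim\|F\|\|u\|+\tau\|u\|\|u\|_{-1}.$$
The equation for $u$ gives $\tau^2\|u\|_{-1}\lesssim\|u\|+\|F\|$ for large $\tau$. Hence $\|u\|\lesssim\|F\|$ and $\|v\|\lesssim\tau\|f\|$. This is the required bound, since $p\gamma=1$. ∎

By (2.3) and interpolation,
$$\|\mathcal F(U)-AU\|_{X^0}\le C\|U\|_m^2\le C\delta\|U\|_{X^0}. \tag{3.4}$$
The next lemma turns a high-norm bound into decay at the full linear rate. Let $\Pi_{\ge N}$ be the projection onto frequencies $|\xi|\ge N$.

**Lemma 3.2.** *For $s>0$ there is $\theta_s>0$ with the following property. Let $U\in C([0,T);H^{2m})$ solve (1.1) with $\delta\le\delta_0$ and $\int_{t_0}^T\delta\,dt\le\theta_s$. Suppose*
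$$\|\Pi_{\ge N}U(t)\|_{X^0}\le \mathsf M N^{-s}\quad\text{for }1\le N\le(1+t)^\gamma .$$
*Then $\|U(t)\|_{X^0}\le C(s,t_0)\,\mathsf M\,(1+t)^{-\gamma s}$ on $[0,T)$.*

*Proof.* Let $y=\|U\|_{X^0}$ and $\theta=\theta_s$. Taking $N=1$ shows that $y\le\mathsf M$. For $t\ge\max(t_0,\theta^{-1/\gamma})$, use Duhamel's formula on $[t,2t]$ and split $U(t)$ at frequency $N=\theta t^\gamma$. Proposition 3.1 and (3.4) give
$$y(2t)\le C\theta^py(t)+C\mathsf M(\theta t^\gamma)^{-s}+C\theta\sup_{[t,2t]}y .$$
For $T'<T$, the quantity $\bar y=\sup_{t\le T'}(1+t)^{\gamma s}y(t)$ therefore satisfies
$$\bar y\le C2^{\gamma s}(\theta^p+\theta)\bar y+C(s,t_0,\theta)\mathsf M .$$
Choose $\theta$ so that the coefficient of $\bar y$ is at most $1/2$. ∎

## 4. Gravity waves: proof of Theorem 1

Here $\kappa=0$ and $\Omega=G_0^{1/2}$. To construct solutions we also consider
$$\partial_tU=\mathcal F(U)+\nu\Delta U,\qquad0\le\nu\le1. \tag{4.1}$$

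### 4.1 The top-order equation

Let $U$ be a smooth solution of (4.1) with $\delta\le\delta_0$, and let $s\ge2m$ be even. Define
$$\zeta=\Lambda^s\eta,\qquad\omega=\Lambda^s\psi-B\zeta,\qquad w=(\zeta,\Omega\omega).$$
Then $\|w\|\simeq\mathcal N_s(U)$, because the mean of $\omega$ is that of $-B\zeta$.

Put $\chi_0=\chi$ for (P1) and (P2), and $\chi_0=0$ for (P3). The operator $\mathcal D_s=\Lambda^s\mathcal D\Lambda^{-s}$ belongs to $\chi_0+\Psi^{-1}$. Define
$$a=1+(\partial_t-\nu\Delta)B+V\cdot\nabla B+\chi_0B,$$
$$Z=\operatorname{diag}\big(a-1,\ \Omega^{-1}(G(\eta)-G_0)\Omega^{-1}\big),\qquad\mathbb D_s=\operatorname{diag}(0,\ \Omega\mathcal D_s\Omega^{-1}).$$
Thus $a$ is the Taylor coefficient, modified by the damping.

By (2.3), (2.7) and (4.1), the norms
$$\|(B,V)\|_{2m-1},\quad\|\partial_tU\|_{2m-2},\quad\|\partial_t(B,V)\|_{m-2},\quad\|\partial_t^2U\|_{m-3},\quad\|\partial_t^2B\|_{m-4}$$
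are all $O(\delta)$. So $\|a-1\|_{W^{1,\infty}}+\|\partial_ta\|_{L^\infty}\lesssim\delta$. By Lemma 2.1(a), the self-adjoint operator $Z$ satisfies
$$\|Z\|_{L^2\to L^2}+\|Z\|_{H^1\to H^1}+\|\partial_tZ\|_{L^2\to L^2}\le C\delta, \tag{4.2}$$
with $C$ independent of $s$ and $\nu$.

**Lemma 4.1.** *We have*
$$\partial_tw+V\cdot\nabla w=\Omega J(I+Z)w-\mathbb D_sw+\nu\Delta w+2\nu\big(0,\Omega(\nabla B\cdot\nabla\zeta)\big)+R, \tag{4.3}$$
*where $\|R\|\le C_s\delta\|w\|$.*

*Proof.* Write $O_r$ for any term whose $H^r$ norm is at most $C_s\delta\|w\|$. Since $s$ is even, $\Lambda^s$ is a differential operator and (2.6) applies. By (2.3) and (2.5) with $r=1$, the terms with $j\ge2$ are $O_0$. So (2.2) gives
$$\Lambda^s\mathcal G=G(\eta)\omega-V\cdot\nabla\zeta+O_0. \tag{4.4}$$

We claim that also
$$\Lambda^s\mathcal B+B\Lambda^s\mathcal G=V\cdot\nabla\omega+(V\cdot\nabla B)\zeta+O_{1/2}. \tag{4.5}$$
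By (2.2), the terms with $j=1$ give the displayed expression. The terms with $|\alpha_1|\le s-2$ are $O_{1/2}$, by (2.3) and (2.5) with $r=3/2$.

The remaining terms have $j=2$ and first argument $\dot U=\partial^\beta U$ with $|\beta|=s-1$. Differentiating the second identity in (2.2) in the direction $\partial_iU$ gives
$$(d^2\mathcal B+B\,d^2\mathcal G)[\dot U,\partial_iU]=\partial_iV\cdot(\nabla\dot\omega+\dot\eta\nabla B)-\partial_iB\,\big(G(\eta)\dot\omega-\dot\eta\operatorname{div}V\big).$$
With $\mathcal R=\nabla\partial^\beta\Lambda^{-s}\in\Psi^0$ we have
$$\nabla\dot\omega=\mathcal R\omega+[\mathcal R,B]\zeta-\dot\eta\nabla B .$$
By (2.1), $\|\dot\omega\|_{3/2}\lesssim\|w\|$. So these terms are $O_{1/2}$, which proves (4.5).

For the pressure we have
$$\Lambda^sP=\mathcal D_s(\omega+B\zeta)+O_1=\mathcal D_s\omega+\chi_0B\zeta+O_1 .$$
The first remainder occurs only for (P3). It equals $\Lambda^s\mathcal K(\mathcal G-G_0\psi)$ and is controlled by (2.7). Combining these formulas,
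$$(\partial_t-\nu\Delta+V\cdot\nabla)\zeta=G(\eta)\omega+O_0,$$
$$(\partial_t-\nu\Delta+V\cdot\nabla)\omega=-a\zeta-\mathcal D_s\omega+2\nu\nabla B\cdot\nabla\zeta+O_{1/2}.$$
Apply $\Omega$ to the second equation. By (2.1), $[\Omega,V]\cdot\nabla\omega=O_0$, and (4.3) follows. ∎

### 4.2 Two energy estimates

**Proposition 4.2.** *Let $U$ be as above on an interval $[t_0,t]$.*

*(a) Uniformly in $\nu\in[0,1]$, $\ \mathcal N_s(U(t))\le C_se^{C_s(t-t_0)}\mathcal N_s(U(t_0))$.*

*(b) There is $\delta_s>0$ such that, if $\nu=0$ and $\delta\le\delta_s$ on $[t_0,t]$, then*
$$\mathcal N_s(U(t))\le C_s\exp\Big(C_s\int_{t_0}^t\delta\Big)\mathcal N_s(U(t_0)).$$

*Proof.* We first show that
$$|\langle(I+Z)w,V\cdot\nabla w\rangle|\le C\delta\|w\|^2. \tag{4.6}$$
For $I$ and for $a-1$, integrate by parts. By (2.1), the second entry of $Z$ contributes
$$\langle(G(\eta)-G_0)\omega,V\cdot\nabla\omega\rangle+O(\delta\|w\|^2).$$
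Lemma 2.1(c), applied to $\eta$ and to $0$, bounds this.

(a) Pair (4.3) with $(I+Z)w$. The term $\Omega J(I+Z)w$ contributes nothing, since $\Omega J$ is skew-adjoint. By (4.2), the viscous terms contribute at most $-\nu\|\nabla w\|^2+C\nu\delta\|w\|_1^2$. This is nonpositive for small $\delta_0$, since $w$ has mean zero. As $\mathbb D_s$ is bounded,
$$\frac d{dt}\langle(I+Z)w,w\rangle\le C_s\|w\|^2 .$$
Gronwall's lemma gives (a).

(b) Let $n=2s-1$, $2s+1$, $2s$ for (P1), (P2), (P3) respectively. Define
$$\mathcal C=\mathbb A^nM\Omega^{-1}\Lambda^{-s}.$$
This operator has three properties.

1. It is an isomorphism of mean-zero $L^2$ pairs, by the choice of $n$.
2. It satisfies $\mathcal C(\Omega J-\mathbb D_s)=\mathbb A\mathcal C$, because $M\mathcal D=DM$.
3. On mean-zero pairs, $\mathcal C^*\mathcal C=I+K$ with $K=K^*\in\Psi^{-1/2}$.

For the third property, note that $D$ has order at most $0$, so $\mathbb A^n\in\Omega^nJ^n+\Psi^{(n-1)/2}$. Also $\Omega^{n-1}M\Lambda^{-s}-I$ is smoothing. Hence $\mathcal C\in J^n+\Psi^{-1/2}$, and $J^n$ is orthogonal.

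Now set
$$E=\langle(I+K+Z)w,w\rangle=\|\mathcal Cw\|^2+\langle Zw,w\rangle .$$
If $\delta\le\delta_s$, then $E\simeq\|w\|^2$. The commutator $[K,V\cdot\nabla]=[K,V]\cdot\nabla+V\cdot[K,\nabla]$ has $L^2$ operator norm at most $C_s\delta$, by (2.1). So (4.6) holds with $I+K+Z$ in place of $I+Z$.

Using (4.3) and the skew-adjointness of $\Omega J$, we obtain
$$\tfrac12\dot E=\langle(I+K)w,(\Omega J-\mathbb D_s)w\rangle+\langle\Omega Kw,JZw\rangle-\langle Zw,\mathbb D_sw\rangle+O(\delta\|w\|^2).$$
The first term equals $\langle\mathcal Cw,\mathbb A\mathcal Cw\rangle\le0$. The next two are $O(\delta\|w\|^2)$, because $\Omega K$ and $\mathbb D_s$ are bounded. Thus $\dot E\le C_s\delta E$, which proves (b). ∎

### 4.3 Local existence and uniqueness

Let $U_0$ be smooth with $\mathcal N_{2m}(U_0)$ sufficiently small. For $\nu>0$, the heat semigroup and the Lipschitz property of $\mathcal F:H^s\to H^{s-1}$ give a local solution of (4.1) by contraction. By (2.7), it continues and remains smooth as long as $\delta\le\delta_0$.

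Proposition 4.2(a) with $s=2m$ shows that this solution exists on $[0,1]$ with $\delta\le\delta_0/2$. The same proposition bounds all its Sobolev norms uniformly in $\nu$. By Arzelà–Ascoli, a subsequence converges as $\nu\to0$ to a smooth solution of (1.1) on $[0,1]$.

For uniqueness, let $U,U'\in C([0,T];H^{2m})$ be solutions of norm at most $\delta_0$. Their difference satisfies
$$\partial_t\dot U=d\mathcal F(U)\dot U+\varrho,\qquad\|\varrho\|_1\lesssim\|\dot U\|_m^2\lesssim\|\dot U\|_0 .$$
By (2.2), $w=(\dot\eta,\Omega\dot\omega)$ satisfies (4.3) with $s=0$, $\nu=0$ and $\|R\|\le C\|w\|$. The proof of Proposition 4.2(a) gives $\|w(t)\|\le Ce^{Ct}\|w(0)\|$. By continuity, any solution in $C([0,T];H^{2m})$ therefore agrees with a solution that has the same data and satisfies $\delta\le\delta_0/2$.

### 4.4 Proof of Theorem 1(a)

First let $U_0$ be smooth. Let $[0,T)$ be the maximal interval on which a smooth solution exists and satisfies
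$$\delta(t)\le\delta_0(1+t)^{-2}. \tag{4.7}$$
Fix an even $s\ge s_0$. By (4.7), there is $t_s$, independent of the solution, after which $\delta\le\delta_s$ and the remaining integral of $\delta$ is at most $\theta_s$. Use Proposition 4.2(a) before $t_s$ and (b) after it:
$$\mathcal N_s(U(t))\le C_s\mathcal N_s(U_0)\quad\text{on }[0,T). \tag{4.8}$$

Since $\Lambda^s\psi=\omega+B\zeta$,
$$\|\Pi_{\ge N}U\|_{X^0}\le C_sN^{-s}(1+N^{1/2}\delta)\,\mathcal N_s(U).$$
For $N\le(1+t)^\gamma$ we have $N^{1/2}\delta(t)\le1$, because $\gamma\le2$. Lemma 3.2 gives
$$\|U(t)\|_{X^0}\le C_s(1+t)^{-\gamma s}\mathcal N_s(U_0). \tag{4.9}$$

Interpolate (4.8) and (4.9) with $s=s_0=2m+6$. Since $\gamma\ge1/3$, for small $\varepsilon_0$ we get
$$\delta(t)\le C\varepsilon_0(1+t)^{-6\gamma}\le\tfrac12\delta_0(1+t)^{-2}.$$
This improves (4.7). Also $\mathcal N_{2m}(U(t))\le C\varepsilon_0$, so Section 4.3 continues the solution past any finite $T$. Hence $T=\infty$, and (4.8) and (4.9) are the asserted bounds.

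For general data let $U_0^N=\varphi_NU_0$, where $\varphi_N$ is a smooth frequency cutoff at scale $N$, and let $B^N=B(U_0^N)$. The good unknown of $U_0^N$ is
$$\varphi_N\omega+[\varphi_N,B]\zeta+(B-B^N)\varphi_N\zeta .$$
By (2.1) and $\|B-B^N\|_{m-2}\lesssim N^{-m}$, we have $\mathcal N_s(U_0^N)\le C_s\mathcal N_s(U_0)$. After decreasing $\varepsilon_0$, the corresponding smooth solutions are global. A subsequence converges in $C_{\rm loc}([0,\infty);H^{2m})$, and the bounds pass to the limit by weak lower semicontinuity. ∎

### 4.5 Proof of Theorem 1(b)

Choose a nonzero $\phi\in C^\infty$ with $\chi\phi=0$. For a large integer $N$, let $u$ be $\phi e^{iNx_1}$ minus its mean, and put $\Phi=(u,i\Omega^{-1}u)$. Then
$$\|(\Omega-\sqrt N)u\|\lesssim N^{-1/2},\qquad\|\Omega\mathcal D\Omega^{-1}u\|\lesssim N^{-1}.$$
So $\|(A-i\sqrt N)\Phi\|_{X^0}\lesssim N^{-1/2}$, and hence
$$\|e^{tA}\Phi-e^{it\sqrt N}\Phi\|_{X^0}\le CtN^{-1/2}.$$
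Moreover $\|\operatorname{Re}(e^{i\alpha}\Phi)\|_{X^0}\simeq\|u\|\simeq1$ for all real $\alpha$.

Take $N\simeq C_1t^2$ with $C_1$ large, and $U_0=c_s\varepsilon N^{-s}\operatorname{Re}\Phi$. For small $c_s$, both $\mathcal N_{s_0}(U_0)$ and $\mathcal N_s(U_0)$ are at most $\varepsilon$. Also $\|e^{tA}U_0\|_{X^0}\ge c\|U_0\|_{X^0}$.

By part (a), $\int_0^\infty\delta\le C\varepsilon$. Duhamel's formula, (3.4) and Gronwall's lemma give
$$\|U(t)-e^{tA}U_0\|_{X^0}\le C\varepsilon\|U_0\|_{X^0}.$$
For small $\varepsilon_0$ we conclude that $\|U(t)\|_{X^0}\gtrsim c_s\varepsilon N^{-s}$, which proves (b). ∎

## 5. Surface tension: proof of Theorem 2

When $\kappa>0$, time derivatives control spatial regularity, and they commute with the damping. Their use for undamped capillary waves appears in [RT].

By Zakharov's formulation, (1.1) is $\partial_tU=J\nabla\mathcal H(U)-(0,P)$, modulo constants. Let $\mathcal Q(U)=J(\nabla\mathcal H(U)-\mathcal H''(0)U)$, so that $d\mathcal Q(0)=0$. By (2.3) and the explicit form of the curvature term,
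$$\|d^j\mathcal Q(U)[U_1,\dots,U_j]\|_{X^{r-3/2}}\le C_j\|U_1\|_{X^r}\prod_{i\ge2}\|U_i\|_m,\qquad0\le r\le2. \tag{5.1}$$
Note that $J^{-1}X^{-3/2}=(X^0)^*$.

Let $\Pi_N$ project onto $0<|\xi|\le N$. On its range we solve the Galerkin system
$$\partial_tU=\Pi_N\big(J\nabla\mathcal H(U)-(0,P)\big),\qquad U(0)=\Pi_NU_0, \tag{5.2}$$
with $P=\mathcal D\psi$ or $P=\mathcal K\partial_t\eta$. It has the form $\partial_tU=A_NU+L_N\mathcal Q(U)$. The operators $L_N$ are bounded on each $X^r$. By its triangular structure, $A_N=\Pi_NA$ is an isomorphism from $\Pi_NX^{r+3/2}$ to $\Pi_NX^r$. These bounds, and all constants below, are uniform in $N$.

Write $s=3k/2$, $s'=s/2+m+1$, $\delta'=\|U\|_{X^{s'}}$ and $U^{(j)}=\partial_t^jU$. Note that $2m\le s'<s-2$. In Steps 1 and 2 we assume that $\|U\|_{X^s}$ is small.

**Step 1: time derivatives.** We claim that
$$\|U^{(j)}\|_{X^{q-3j/2}}\le C\|U\|_{X^q}\qquad(2m\le q\le s,\ \ 3j/2\le q). \tag{5.3}$$
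Suppose this holds up to order $j$. Write $q-3j/2=n+r$ with $n$ a nonnegative integer and $0\le r<1$. Expand $\partial_x^\beta\partial_t^j\mathcal Q(U)$, $|\beta|\le n$, as in (2.6). Give $\partial_x$ weight $1$ and $\partial_t$ weight $3/2$.

Apply (5.1) with the heaviest factor first. Its $X^r$ norm is at most $C\|U\|_{X^q}$. Every other factor has weight at most $q/2\le q-m$, so its $H^m$ norm is at most $C\|U\|_{X^q}$. This bounds $\partial_t^j\mathcal Q(U)$ in $X^{q-3(j+1)/2}$, and the equation gives (5.3) for $j+1$.

Now repeat the argument with $q=s$, estimating the lighter factors by (5.3) with $q=s'$. For the term with a single factor, use $d\mathcal Q(0)=0$. We obtain, for $j\le k$,
$$\|\partial_t^j\mathcal Q(U)\|_{X^{s-3(j+1)/2}}\le C\delta'\|U\|_{X^s},\qquad\|U^{(k)}-A_N^kU\|_{X^0}\le C\delta'\|U\|_{X^s}. \tag{5.4}$$
In particular $\|U^{(k)}\|_{X^0}\simeq\|U\|_{X^s}$.

**Step 2: the energy.** Write $\partial_t^k\nabla\mathcal H(U)=\mathcal H''(U)U^{(k)}+\rho$. Each term of $\rho$ or $\partial_t\rho$ has at least two factors. The heaviest has weight at most $s$, and the others have weight at most $s/2+3/4$. By (5.1) and (5.3),
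$$\|\rho\|_{(X^0)^*}+\|\partial_t\rho\|_{(X^0)^*}\le C\delta'\|U\|_{X^s}.$$
Hence
$$E=\tfrac12\langle\mathcal H''(U)U^{(k)},U^{(k)}\rangle+\langle\rho,U^{(k)}\rangle\simeq\|U\|^2_{X^s},$$
and
$$\dot E=\langle\partial_t^k\nabla\mathcal H(U),U^{(k+1)}\rangle+\tfrac12\langle(\partial_t\mathcal H''(U))U^{(k)},U^{(k)}\rangle+\langle\partial_t\rho,U^{(k)}\rangle .$$
The last two terms are $O(\delta'E)$. By (5.2), the first equals $-\langle\partial_t^kP,\eta^{(k+1)}\rangle$. For (P3) and (P4) this is nonpositive.

For (P1) and (P2), (5.4) shows that the first term equals
$$-\langle\mathcal D\psi^{(k)},G_0\psi^{(k)}\rangle+O(\delta'E)=-\langle\Sigma D\Sigma^{-1}u,u\rangle+O(\delta'E),$$
where $u=G_0^{1/2}\psi^{(k)}$ and $\Sigma=G_0^{1/2}M^{-1}$. The symmetric part of $\Sigma D\Sigma^{-1}$ is
$$D+\tfrac12\Sigma^{-1}[\Sigma,[\Sigma,D]]\Sigma^{-1}\in D+\Psi^{-2}.$$
Here $D\ge0$, and (5.4) gives $\|u\|_{-1}\lesssim\|U\|_{X^{s-1}}+\delta'\|U\|_{X^s}$. Put $\iota=1$ for (P1) and (P2), and $\iota=0$ otherwise. In all cases,
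$$\dot E\le C\delta'E+C\iota\|U\|^2_{X^{s-1}}. \tag{5.5}$$

**Step 3: global existence.** Fix a small $\theta>0$, and let $\varepsilon=\|U_0\|_{X^s}\ll\theta$. Set
$$I(t)=\int_0^t\big(\delta'+\iota\|U\|_{X^{s-1}}^2\big).$$
Let $T_N\le\infty$ be the first time at which $I=\theta$ for the solution of (5.2). By (5.5) and continuity, up to time $T_N$ the solution stays small and
$$\|U(t)\|_{X^s}^2\le C\varepsilon^2+C\iota\int_0^t\|U\|^2_{X^{s-1}}\le C'\theta. \tag{5.6}$$

Along a subsequence, $T_N\to T>0$ and the solutions converge in $C_{\rm loc}([0,T);X^{s-1})$ to a solution $U$ of (1.1). It satisfies (5.6) and $I(T)\le\theta$. Since the integrands are uniformly bounded, $I(T)=\theta$ if $T<\infty$.

Put $\mathsf M=\sup_{t<T}\|U(t)\|_{X^s}$. In the "exp" cases, use for now the value of $\gamma$ for arbitrary $\chi$. Lemma 3.2 with $t_0=0$ and interpolation give
$$\|U(t)\|_{X^r}\le C\mathsf M(1+t)^{-\gamma(s-r)},\qquad0\le r\le s. \tag{5.7}$$

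If $\iota=0$, then (5.6) gives $\mathsf M\le C\varepsilon$. If $\iota=1$, then $\gamma=1$. In (5.6), use Gronwall's lemma on $[0,t_1]$ and (5.7) after $t_1$:
$$\mathsf M^2\le C(t_1)\varepsilon^2+C\mathsf M^2/t_1 .$$
For large $t_1$ this again gives $\mathsf M\le C\varepsilon$.

Since $\gamma(s-s')>1$, (5.7) yields $I(T)\le C\varepsilon<\theta$. So $T=\infty$, and (5.7) gives the stated bounds. In the "exp" cases, $y=\|U\|_{X^0}$ satisfies
$$e^{ct}y(t)\le Cy(0)+C\int_0^t\delta(t')\,e^{ct'}y(t')\,dt' .$$
Since $\delta$ is integrable, Gronwall's lemma gives exponential decay.

**Step 4: uniqueness.** The difference of two small solutions satisfies
$$\partial_t\dot U=J\mathcal H''(U)\dot U-(0,\dot P)+\varrho,\qquad\|\varrho\|_{X^0}\lesssim\|\dot U\|_m^2\lesssim\|\dot U\|_{X^0},$$
where $\dot P=\mathcal D\dot\psi$ or $\dot P=\mathcal K\,d\mathcal G[\dot U]$. In both cases $-\langle\dot P,d\mathcal G[\dot U]\rangle\le C\|\dot U\|^2_{X^0}$. Therefore $\frac d{dt}\langle\mathcal H''(U)\dot U,\dot U\rangle\le C\|\dot U\|_{X^0}^2$, and uniqueness follows as in Section 4.3. ∎

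## 6. Ill-posedness: proof of Theorem 3

We follow Hadamard's principle: for an elliptic evolution equation, existence of a solution forces extra regularity of the data. To localize the nonlocal equation we use a version of Angenent's parameter trick [An].

Let $U$ be as in (a), with $\chi(x_0)V(0,x_0)\ne0$. After decreasing $T$, we have $\|\eta(t)\|_{10}\le\delta_1$, and $\chi V\neq0$ on $[0,T]\times\overline I$ for an open interval $I\ni x_0$. Choose a real $\vartheta\in C_c^\infty(I)$ equal to $1$ near $x_0$. Let $Y=\vartheta\partial_x$, with flow $\Phi_\tau$.

In this section $\mathcal F$ omits the constant $c(t)$, which $Y$ annihilates, and its arguments need not have mean zero.

### 6.1 Two facts

Both facts hold if $\delta_1$ is small enough.

**(F1)** *Let $\mathcal F_\tau(U)=\mathcal F(U\circ\Phi_{-\tau})\circ\Phi_\tau$ and $\frac52\le\sigma\le10$. The map $(\tau,U)\mapsto\mathcal F_\tau(U)$ is $C^\infty$ from $\mathbb R\times H^\sigma$ to $H^{\sigma-1}$, for small $\tau$ and $\|\eta\|_\sigma<2\delta_1$. The same holds for $B$ and $V$.*

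To see this, let $\tilde\eta$ be the Poisson extension of $\eta$. Parametrize the fluid below the curve $(\Phi_\tau(x),\eta(x))$ by
$$(x,z)\mapsto\big(\Phi_{\tau\theta(z)}(x),\ z+\theta(z)\tilde\eta(x,z)\big).$$
The resulting matrix $\mathcal M$ is small and depends smoothly on $(\tau,\eta)$ in the algebra $H^{\sigma-1/2}(\mathcal S)$. The projection $\Pi$ is bounded on this space, by elliptic regularity in the flat strip. By the first formula in (2.4), the trace of $\nabla\varphi$ in $H^{\sigma-1}$ depends smoothly on $(\tau,U)$. The maps in (F1) are smooth pointwise functions of this trace and of $\tau,x,\eta,\eta_x$.

In particular, our solution has $B,V\in C^1([0,T];H^8)$.

**(F2)** *The operator $G(\eta)-\Lambda:L^2\to H^3$ is bounded, uniformly for $\|\eta\|_{10}\le\delta_1$.*

Map the fluid conformally onto a flat periodic strip or half-plane. Let $\beta$ be the induced circle diffeomorphism. It is $C^9$, with uniform bounds, by the Kellogg–Warschawski theorem. Conformal invariance gives
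$$G(\eta)f=\beta'\cdot\big(\widetilde G_0(f\circ\beta^{-1})\big)\circ\beta ,$$
where $\widetilde G_0$ is the flat operator, so that $\widetilde G_0-\Lambda$ is smoothing. Recall that
$$\Lambda f=\frac1\pi\partial_x\int\log\Big|2\sin\frac{x-x'}2\Big|\,f'(x')\,dx' .$$
The rest of $G(\eta)-\Lambda$ therefore has kernel
$$-\frac1\pi\partial_x\partial_{x'}\log\frac{\sin\frac12(\beta(x)-\beta(x'))}{\sin\frac12(x-x')},$$
which is $C^6$. This proves (F2).

### 6.2 Proof of Theorem 3(a)

Let $\mathscr C^r$ denote the functions that are continuous in time with values in $H^\sigma$ for every $\sigma<r$. We prove by induction on $k$ that $Y^jU\in\mathscr C^4$ for $j\le k$, on some interval $[0,T_k]$ with $T_k>0$. At $t=0$ this shows that $\psi_0$ is smooth near $x_0$. The case $k=0$ is given.

**The equation for $Y^kU$.** Assume the claim for $k-1$. Then $W=Y^kU\in\mathscr C^3$, and $\tau\mapsto U\circ\Phi_\tau$ is $C^k$ in $H^\sigma$ for $\sigma<3$. Differentiate the identity
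$$\mathcal F(U)\circ\Phi_\tau=\mathcal F_\tau(U\circ\Phi_\tau)$$
$k$ times at $\tau=0$. Every term on the right other than $d\mathcal F(U)W$ involves only $Y^jU$ with $j<k$. By (F1), these terms lie in $\mathscr C^3$.

Write $\equiv$ for equality modulo $\mathscr C^3$, so that $\partial_tW\equiv d\mathcal F(U)W$. Put $\zeta=Y^k\eta$ and $\omega=Y^k\psi-B\zeta$. By (2.2) and (F2),
$$\partial_t\zeta\equiv\Lambda\omega-V\partial_x\zeta,\qquad\partial_t\omega\equiv-V\partial_x\omega-\chi(\Lambda\omega-V\partial_x\zeta).$$

Let $w=\Pi_+(\zeta,\omega)$, where $\Pi_+$ projects onto positive frequencies. Commutators of first-order multipliers with $H^8$ functions are bounded on $H^\sigma$ for $0\le\sigma\le3$. Hence
$$\partial_tw\equiv\begin{pmatrix}-iV&1\\ i\chi V&-iV-\chi\end{pmatrix}\Lambda w. \tag{6.1}$$
Since $\zeta$ and $\omega$ are supported in $\operatorname{supp}\vartheta$, the function $\Lambda w$ is smooth in $x$ outside that set. We may therefore modify $\chi$ and $V$ in (6.1) outside a neighbourhood of it, so that $\chi>0$ and $V\neq0$ on all of $\mathbb T$.

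**Diagonalization.** Define
$$\mu_\pm=\tfrac12\Big(-\chi\pm\sqrt{\chi^2+4i\chi V}\Big),\qquad z_\pm=(\mu_\pm+\chi)w_1+w_2 .$$
Since $\chi V\ne0$, the principal square root has real part greater than $\chi$. So $\pm\operatorname{Re}\mu_\pm\ge2c>0$. From $\mu_\pm^2+\chi\mu_\pm=i\chi V$ and (6.1),
$$\partial_tz_\pm\equiv(\mu_\pm-iV)\Lambda z_\pm .$$

Let $z_{\pm,N}$ be the Littlewood–Paley piece at frequency $N$, and fix $0<\sigma<3$. It solves the same equation with an $L^2$ error $O(N^{-\sigma})$. Commuting $\Lambda^{1/2}$ with the coefficient gives, for large $N$,
$$\pm\frac d{dt}\|z_{\pm,N}\|\ge cN\|z_{\pm,N}\|-CN^{-\sigma}.$$
Integrate backward from $T_{k-1}$ for $z_+$, and forward from $0$ for $z_-$:
$$\|z_{+,N}(t)\|\le Ce^{-cN(T_{k-1}-t)}+CN^{-\sigma-1},\qquad\|z_{-,N}(t)\|\le\|z_{-,N}(0)\|+CN^{-\sigma-1}.$$

**Closing the induction.** Take $T_k=T_{k-1}/2$. The first inequality gives $z_+\in\mathscr C^4$ on $[0,T_k]$, including at $t=0$. Since $\eta_0$ is smooth, so is $w_1(0)$. Hence
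$$z_-(0)=z_+(0)+(\mu_--\mu_+)w_1(0)\in H^{\sigma+1}\quad\text{for all }\sigma<3 .$$
The second inequality now gives $z_-\in\mathscr C^4$. Since $\mu_+\ne\mu_-$, we get $w\in\mathscr C^4$. As $\zeta$ and $\omega$ are real, $Y^kU\in\mathscr C^4$. This completes the induction. ∎

### 6.3 Proof of Theorem 3(b)

Let $F_n$ be the set of mean-zero $\psi_0\in H^{11}$ for which there is a solution $U\in C([0,1/n];H^{10})$ with data $(\eta_0,\psi_0)$, such that $\|U(t)\|_{11}\le n$ and $\|\eta(t)\|_{10}\le\delta_1$. By Arzelà–Ascoli, $F_n$ is closed in $H^{11}$. Every $\psi_0$ admitting a solution in some $C([0,T];H^{11})$ lies in some $F_n$.

Suppose $F_n\cap C^\infty$ has an interior point in the mean-zero $C^\infty$ functions. By density and closedness, $F_n$ then contains an open ball of mean-zero $H^s$ functions for some $s\ge11$.

Fix $x_0$ with $\chi(x_0)>0$. The linear functional $\psi_0\mapsto V(\eta_0,\psi_0)(x_0)$ is continuous. It is nonzero, since it equals $1+O(\delta_1)$ at $\psi_0=\sin(x-x_0)$. So the ball contains a $\psi_0$ for which $V(0,x_0)\ne0$ and which is not smooth in any neighbourhood of $x_0$. This contradicts (a).

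Thus each $F_n\cap C^\infty$ is closed and nowhere dense, and Baire's theorem proves (b). ∎

**Remark.** The same proof treats the variant $P=\chi\,\partial_t\eta/\sqrt{1+\eta_x^2}$, in which the pressure is proportional to the normal velocity. In (6.1), the entry $i\chi V$ becomes $i\chi\psi_x(1+\eta_x^2)^{-3/2}$, and the diagonal $\chi$ becomes $\chi(1+\eta_x^2)^{-1/2}$. The condition $\chi V\neq0$ becomes $\chi\psi_x\neq0$.
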